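\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\rb}{\bar\rho}
\newcommand{\kb}{\bar k}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wdeg}{wdeg}

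\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title{Real multiplication and Mordell--Weil ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rank of an abelian variety over $\Q$ with real multiplication is at most an absolute constant times the logarithm of its conductor. The constant is independent of the dimension, as the Birch and Swinnerton-Dyer conjecture predicts. We deduce this from a logarithmic bound for the mod $2$ Galois cohomology of Hilbert newforms with trivial central character, which needs no hypothesis on the residual image.
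\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\Q$ of conductor $N_A$. By making the weak Mordell--Weil theorem explicit, Ooe and Top \cite{OT} showed that $\rank A(\Q)\le c\log N_A$, where $c$ depends on $\dim A$ (see also \cite[Prop.\ 5.1]{Re}). The descent passes through a field of torsion points, and so $c$ grows at least exponentially with the dimension.

The Birch and Swinnerton-Dyer conjecture predicts that the dimension plays no role, at least when $A$ is modular. Indeed, by Jensen's formula, the $L$-function of a weight two newform of level $N$ vanishes to order $O(\log N)$ at the center. Sharper estimates for analytic ranks were found by Mestre \cite{Me} and Brumer \cite{Br} under the Riemann hypothesis, and unconditionally on average by Kowalski and Michel \cite{KM}. But analytic ranks larger than one are not known to control rational points.

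We prove the predicted bound for every abelian variety with real multiplication. To our knowledge, no bound of this strength was known uniformly in the dimension. The principle of the proof is that a large Selmer group at a prime above $2$ forces exponentially many congruences between modular forms. The number of modular forms available is polynomial in the level.

\subsection{Setup}
Let $F$ be a totally real field. Let $\pi$ be a Hilbert newform over $F$ with even weights, all at least $2$, with trivial central character, and with conductor $\fc$. Let $\lambda\mid 2$ be a prime of its coefficient field $E$, and let $V_{\pi,\lambda}$ be the associated two-dimensional Galois representation \cite{Ca,Ta}. Its semisimplified reduction is a homomorphism
\[
\rb: G_F\longrightarrow \SL_2(\overline{\F}_2),
\]
because the cyclotomic character is trivial modulo $2$. For the same reason, Tate twists do not change $\rb$.

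An abelian variety $A$ over $F$ has \emph{real multiplication} if $\End_F(A)\otimes\Q$ contains a totally real field of degree $\dim A$.

\subsection{Main results}

\begin{thmA}
There is an absolute constant $C$ such that
\[
\rank A(\Q)\le C\log N_A
\]
for every abelian variety $A$ over $\Q$ with real multiplication.
\end{thmA}

Thus, for each individual weight two newform $f$ on $\Gamma_0(N)$, the space $A_f(\Q)\otimes\Q$ has dimension $O(\log N)$ over the coefficient field of $f$. Both sides of the inequality are additive, so it also holds for every quotient of $J_0(N)$. Theorem A follows from a statement about Galois cohomology.

\begin{thmB}
There is a constant $C_F$, depending only on $F$, with the following property. Let $\n$ be a non-zero ideal divisible by $2\fc$, and let $S$ be the set of places dividing $\n\infty$. Then
\[
\dim H^1(G_{F,S},\rb)\le C_F\log \Nm\n .
\]
\end{thmB}

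\begin{corC}
The following hold with implied constants depending only on $F$.
\begin{enumerate}[leftmargin=2em]
\item For every $j\in\Z$, the Bloch--Kato Selmer group $H^1_f(F,V_{\pi,\lambda}(j))$ has dimension $O(\log 2\Nm\fc)$. In particular, the bound is independent of the weights.
\item Let $A$ be an abelian variety over $F$ with real multiplication by $E$ whose $\lambda$-adic Tate module is $V_{\pi,\lambda}$. Then $\rank A(F)=O(\dim A\cdot\log 2\Nm\fc)$.
\end{enumerate}
\end{corC}

\begin{rem}
Both the prime $2$ and the equality $\det\rb=1$ are used in an essential way. We do not treat abelian varieties of $\GL_2$-type whose endomorphism field is CM.
\end{rem}

\subsection{Selmer groups and congruences}
In characteristic $2$, the Frobenius twist of $\rb$ is a subquotient of $\ad\rb$. Dummigan \cite{Du} used this to relate $2$-Selmer groups to deformation rings, in connection with Watkins's conjecture on the modular degree; see also \cite{CE,DK}. When $\rb$ has non-solvable image, we combine his observation with patching \cite{TW,Di}. We choose $n$ Taylor--Wiles primes, with $n$ close to $\dim H^1(G_{F,S},\ad\rb)$, whose diamond operators are trivial modulo the square of the maximal ideal. The space of forms congruent to $\pi$ then has dimension at least $2^n$. No $R=\mathbb{T}$ theorem is needed.

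\subsection{The reducibility ideal}
When $\rb$ is reducible or dihedral, there are no such primes. The image can still be large, so descent does not help either. We restrict the Galois pseudorepresentation to a subgroup on which $\rb$ is reducible. Following Bella\"iche and Chenevier \cite[\S1.5]{BC} and Wake and Wang-Erickson \cite[\S7.3]{WWE}, we describe its reducibility ideal using the off-diagonal entries of a Cayley--Hamilton algebra.

The reducible locus is made small by imposing a condition of Steinberg type at a few primes and placing the Taylor--Wiles primes well with respect to them. This device appears, for odd $p$, in the tame version of the Skinner--Wiles method \cite{SW} due to Dotto and Thorne \cite{DT}. Our new ingredient is a further choice of Taylor--Wiles primes, after which the leading relations of the reducibility ideal are given by an almost generic matrix. Intersection theory then shows that the patched Hecke algebra has exponentially large multiplicity.

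\subsection{Outline}
In \S\ref{sec:prelim} we fix auxiliary data, and in \S\ref{sec:hecke} we construct the Hecke modules. The non-solvable case of Theorem B is proved in \S\ref{sec:nonsolv}. In \S\ref{sec:mult} we prove a lower bound for multiplicities, and in \S\ref{sec:solv} we apply it to the solvable case. Theorem A and Corollary C are deduced in \S\ref{sec:app}.

\subsection{Notation and conventions}
Implied constants depend only on $F$, except in \S\ref{sec:mult}, where they are absolute. We write $G_S=G_{F,S}$ for the Galois group of the maximal extension unramified outside $S$, and $h^i=\dim H^i$. The subgroup of $H^1(G_S,W)$ consisting of classes that are trivial at all places of $S$ is denoted $H^1_0(G_S,W)$. A \emph{pseudorepresentation} is a two-dimensional determinant in the sense of \cite{Ch}. It is given by its trace and determinant, which we write as a pair $(t,d)$ \cite[Ex.\ 1.8]{Ch}. We write $\mult(I,R)$ for the Hilbert--Samuel multiplicity of a local ring $R$ with respect to $I$, and omit $I$ when it is the maximal ideal.

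\section{Preliminaries on Galois cohomology}\label{sec:prelim}

In this section, we make some reductions and choose the auxiliary primes.

\subsection{Reductions}
In proving Theorem B, we may multiply $\n$ by a fixed ideal, since inflation is injective on $H^1$. We may also replace $F$ by a fixed totally real quadratic extension. Indeed, the base change of $\pi$ is cuspidal, its conductor has norm at most $(\Nm\n)^{O(1)}$, and restriction has a kernel of dimension at most $2$ on $H^1$.

We therefore assume that $[F:\Q]$ is even, that $6\mid\n$, and that the primes dividing $\n$ generate the class group. Put $N=\Nm\n$. In \S\ref{subsec:aux} we will add $O(1)$ primes to $S$. With $\delta=\#S$, we have
\begin{equation}\label{eq:delta}
\delta=O(\log N/\log\log N).
\end{equation}

Let $\cO$ be the ring of integers in a large finite extension of $\Q_2$, and let $k$ be its residue field. We assume that $\rb$ is defined over $k$ and that $k$ contains all of its eigenvalues. For a $k[G_S]$-module $W$ of dimension at most $4$, each local cohomology group has dimension $O(1)$. Since $\mu_2$ is a trivial module, Poitou--Tate duality and the Greenberg--Wiles formula \cite[Thms.\ 8.6.7, 8.7.9]{NSW} show that the numbers
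\begin{equation}\label{eq:standard}
h^1(G_S,W)-\dim H^1_0(G_S,W),\quad h^1(G_S,W)-h^1(G_S,W^*),\quad h^1(G_S,k),\quad h^2(G_S,k)
\end{equation}
are all $O(\delta)$. In particular, Theorem B holds if $\rb$ is trivial.

\subsection{The residual image}
By Dickson's classification, a non-trivial $\rb$ is of one of the following types.
\begin{itemize}[leftmargin=3em]
\item[(N)] The image is conjugate to $\SL_2(k_0)$, where $\#k_0\ge4$.
\item[(R)] $\rb=\chi\oplus\chi^{-1}$. In this case we put $K=F$.
\item[(D)] $\rb=\Ind_K^F\chi$ for a quadratic extension $K/F$, and the conjugate of $\chi$ is $\chi^{-1}$.
\end{itemize}
In cases (R) and (D), $\chi$ is a non-trivial character of $G_K$ of odd order.

From now on, $W$ denotes the representation obtained by squaring the matrix entries of $\rb$. Squaring is an automorphism of $k$, so $h^1(G_S,W)=h^1(G_S,\rb)$.

\subsection{Auxiliary primes}\label{subsec:aux}
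We use Weiss's form of Linnik's theorem \cite{We}, \cite[Thm.\ 1.1]{TZ}. It says that an abelian extension $L/K$ has a completely split prime of degree one and of norm at most $(2d_K\mathcal{Q})^{c}$. Here $d_K$ is the absolute discriminant, $\mathcal{Q}$ is the largest norm of the conductor of a character of $\Gal(L/K)$, and $c$ depends only on $[K:\Q]$.

In case (N), put $\Sigma=\emptyset$. In cases (R) and (D), let $c_1$ be the constant of Lemma \ref{lem:tangent}(2) below, which depends only on $F$. Choose a set $\Sigma$ of $c_1+1$ primes $\ell\nmid\n$ of $F$ such that
\[
\rb(\Fr_\ell)=1\quad\text{and}\quad \Nm\ell\le N^{O(1)}.
\]
To see that this is possible, note that $d_K$ and the norm of the conductor of $\chi$ are at most $N^{O(1)}$. Indeed, $\chi$ is tame above $2$, and Swan conductors at odd places do not change under reduction. Now apply Weiss's theorem $c_1+1$ times to fields $L=K(\chi,\mu_M)$. Here $M$ is the $([K:\Q]+2)$th power of the product of the rational primes to be avoided, so that all primes above these ramify in $L/K$. We replace $S$ by $S\cup\Sigma$.

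For $m\ge1$, let $F_m$ be obtained from $F$ by adjoining all $2^m$th roots of all units. It is a Galois $2$-extension unramified outside $2\infty$. Every subgroup of $\Gal(F_m/F)$ is generated by $O(1)$ elements.

\begin{defn}
A \emph{Taylor--Wiles datum of level $m$} is a finite set $Q$ of primes outside $S$ that split completely in $F_m$, such that each $\rb(\Fr_q)$, $q\in Q$, has distinct eigenvalues, together with an ordering $\alpha_q,\beta_q$ of these eigenvalues. We write $G_q$ for a decomposition group at $q$, and $\tau_q\in G_q$ for a lift of a generator of tame inertia.
\end{defn}

\section{Modular forms and Hecke algebras}\label{sec:hecke}

This section contains all of the automorphic input.

\subsection{Quaternionic forms}
Let $\mathbb{D}$ be the quaternion algebra over $F$ ramified exactly at the infinite places. By a \emph{form of level $U$} we mean a function on the finite set
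\[
\mathbb{D}^\times\backslash\GL_2(\mathbb{A}_F^\infty)/U .
\]
We only use subgroups $U$ of the principal congruence subgroup $U(\n)$.

For such $U$, every stabilizer $\mathbb{D}^\times\cap gUg^{-1}$ lies in $\cO_F^\times$. Indeed, if $\gamma$ is in the stabilizer, then $\gamma/\bar\gamma$ is a root of unity congruent to $1$ modulo $3$, so $\gamma=\bar\gamma$.

Let $T_v$ and $Z_v$ be the usual Hecke operators at a good place $v$. Galois representations are normalized so that $\Fr_v$ has characteristic polynomial $X^2-T_vX+\Nm v\,Z_v$. They are compatible with the local Langlands correspondence at all odd places \cite{Ca,Ta}. We use the Jacquet--Langlands correspondence without further comment. Since $U(2)$ acts trivially on the reduction of the standard lattice in any algebraic representation, the system of eigenvalues of $\rb$ occurs in the $k$-valued forms of level $U(\n)$.

A $k$-valued form that factors through the reduced norm is killed by every $T_v$, because $\Nm v+1$ is even. Since $\tr\rb\ne0$, such forms disappear when we localize at $\rb$.

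\subsection{Hecke modules at Taylor--Wiles level}

\begin{prop}\label{prop:hecke}
There are an integer $D\le N^{O(1)}$ and a power $e$ of $2$ with the following property. For each Taylor--Wiles datum $Q$ of level $m$, there exist a finite local $k$-algebra $T$ with residue field $k$, a continuous pseudorepresentation $(t,d):G_{S\cup Q}\to T$ that lifts $\rb$ and whose values generate $T$, and a $T$-module $M$, such that:
\begin{enumerate}[leftmargin=2em]
\item If $A_q$ acts by $a_q=d(\tau_q)-1$, then $M$ is free over $k[A_q:q\in Q]/(A_q^{2^m})$, of rank between $1$ and $D$.
\item On $G_q$, $q\in Q$, the pseudorepresentation is a sum of two $T$-valued characters, lifting $\Fr_q\mapsto\alpha_q$ and $\Fr_q\mapsto\beta_q$. The second is unramified.
\item $t(\phi)=0$ for every Frobenius lift $\phi$ at a prime of $\Sigma$.
\item $(t(g)-\tr\rb(g))^e=(d(g)-1)^e=0$ whenever $g$ lies in an inertia group at an odd place of $S$.
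\end{enumerate}
\end{prop}

\begin{proof}
Let $U_0(Q)\subset U(\n)$ be the subgroup with Iwahori level at $Q$. The lower right entries give a surjection $U_0(Q)\to\Delta=(\Z/2^m)^Q$; call its kernel $U_Q$. Global units have trivial image in $\Delta$, since $Q$ splits in $F_m$. We localize spaces of forms at $\rb$, using the operators outside $S\cup Q$. When $Q$ divides the level, we also localize at $\mathbf{U}_q-\beta_q$ for $q\in Q$, where $\mathbf{U}_q$ is the usual operator at $q$.

\emph{The pseudorepresentation.} Let $\cS$ be the localized space of $\cO$-valued forms that have level $U_Q$ away from $\Sigma$ and Iwahori level at $\Sigma$. The $\cO$-algebra $\mathbb{T}\subset\End(\cS)$ generated by the $T_v$ and $Z_v$ is reduced. By the Chebotarev density theorem, it carries a pseudorepresentation $(t,d)$ whose values generate it. The element $d(\tau_q)$ acts as a generator of the $q$th factor of $\Delta$.

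Let $\pi'$ contribute to $\cS$. Since $\alpha_q\neq\beta_q$, the representation $\pi'_q$ is not a twist of the Steinberg representation. So it is a principal series, and the character singled out by $\mathbf{U}_q$ is unramified. Let $\phi\in G_q$ be a Frobenius lift, and let $\tilde\alpha,\tilde\beta\in\mathbb{T}$ be the roots of its characteristic polynomial, given by Hensel's lemma. The two characters of $G_q$ are
\begin{equation}\label{eq:chars}
g\mapsto\frac{t(g\phi)-\tilde\beta\, t(g)}{\tilde\alpha-\tilde\beta},\qquad g\mapsto\frac{t(g\phi)-\tilde\alpha\, t(g)}{\tilde\beta-\tilde\alpha},
\end{equation}
so they take values in $\mathbb{T}$. This gives (2) in every quotient of $\mathbb{T}$.

At the odd places of $S$, the inertial types of $\pi'$ belong to a finite set that is independent of $Q$ and $m$. So, for $g$ as in (4), the elements $t(g)$ and $d(g)$ take boundedly many values on the eigenforms, all congruent to the residual value. This gives (4) in every quotient of $\mathbb{T}\otimes_\cO k$.

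\emph{The module.} For $\ell\in\Sigma$, let $k_\ell$ be the residue field. Let $\mathsf{e}$ be the endomorphism of $k[\PP^1(k_\ell)]$ that sends each point to the sum of all points. Then $\mathsf{e}^2=0$. Put
\[
\Theta=\bigotimes_{\ell\in\Sigma}\ker(\mathsf{e})/\mathrm{im}(\mathsf{e}).
\]
For a $k$-representation $V$ of $\prod_\Sigma\PGL_2(k_\ell)$, let $M(V)$ be the space of $\prod_\Sigma\GL_2(\cO_{F,\ell})$-equivariant maps from $V$ to the localized $k$-valued forms of level $U_Q$ away from $\Sigma$. Stabilizers are central units, and these act trivially on $V$ and have trivial image in $\Delta$. Hence $M(V)$ is exact in $V$ and free over $k[\Delta]$. In particular, $M=M(\Theta)$ is a subquotient of $\cS\otimes k$. Let $T$ be the image of $\mathbb{T}$ in $\End(M)$.

Passing from full level at $Q$ to level $U_0(Q)$ does not change the rank of a localized space. Indeed, every contributing $\pi'$ is unramified at $Q$, and exactly one of its two $\mathbf{U}_q$-eigenvalues lifts $\beta_q$. So the rank $\dim M^\Delta$ of $M$ is at most the number $D$ of double cosets for $U(\n)$ with Iwahori level at $\Sigma$. We have $D\le N^{O(1)}$.

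\emph{Non-vanishing.} This is a level raising argument, as in \cite{Ri1,Ta}. By the same comparison of ranks, there is a non-zero $k$-valued eigenform $f$ in the localized space of level $U_0(Q)$. It is spherical at $\Sigma$, and we may take $T_\ell f=\tr\rb(\Fr_\ell)f=0$ for $\ell\in\Sigma$. Write $T_\ell=\sum_{x\in\PP^1(k_\ell)}g_x$. The equivariant map
\[
\bigotimes_\ell x_\ell\longmapsto\Big(\prod_\ell g_{x_\ell}\Big)f
\]
on $\bigotimes_\ell k[\PP^1(k_\ell)]$ kills $\mathrm{im}(\mathsf{e})$ in each factor, so it defines an element of $M$.

Let $f'$ be any non-zero form that is spherical at $\ell$ and has the eigenvalues of $\rb$ outside $S\cup Q$. If all $g_xf'$ were equal, then $f'$ would be fixed by two adjacent maximal compact subgroups, and so by $\SL_2(F_\ell)$. By strong approximation it would factor through the reduced norm, which is impossible. Thus $(g_x-g_{x'})f'\ne0$ for some $x,x'$. Applying this to the primes of $\Sigma$ in turn shows that our element of $M$ is non-zero. This proves (1).

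\emph{The trace at $\Sigma$.} On $\cS$, let $\mathsf{e}$ denote the trace from the Iwahori subgroup to $\GL_2(\cO_{F,\ell})$. Its reduction is induced by the endomorphism $\mathsf{e}$ above. Let $\mathsf{w}=\left(\begin{smallmatrix}0&1\\ \varpi_\ell&0\end{smallmatrix}\right)$. We claim that
\[
t(\phi)=\mathsf{ew}+\mathsf{we}-(\Nm\ell+1)\mathsf{w}\quad\text{on }\cS .
\]
If $\pi'_\ell$ is unramified with spherical vector $f$, then $\mathsf{e}f=(\Nm\ell+1)f$ and $\mathsf{ew}f=T_\ell f$. So the identity holds on $f$. It also holds on $\mathsf{w}f$, because both sides commute with $\mathsf{w}$. If $\pi'_\ell$ is an unramified twist of the Steinberg representation, then $\mathsf{e}=0$ and $t(\phi)=-(\Nm\ell+1)\mathsf{w}$. This proves the claim. On $\cS\otimes k$ it shows that $t(\phi)$ maps $\ker(\mathsf{e})$ into $\mathrm{im}(\mathsf{e})$. By exactness, $M$ is a subquotient of $\ker(\mathsf{e})/\mathrm{im}(\mathsf{e})$, and (3) follows.
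\end{proof}

\subsection{Patching}
We need only the following form of the construction of \cite{TW,Di}.

\begin{lem}\label{lem:patch}
Let $P$ be a power series ring over $k$ in finitely many variables, and fix integers $n,c,D,e$. Suppose that for infinitely many $m$ we have a $P$-module $M_m$ and elements $a_{1,m},\dots,a_{n,m},f_{1,m},\dots,f_{c,m}$ of $\m_P$. Assume that the $a_{i,m}$ make $M_m$ free over $k[A_1,\dots,A_n]/(A_i^{2^m})$ of rank between $1$ and $D$, and that $f_{j,m}^eM_m=0$.

Then, along a subsequence, these elements converge to elements $a_i,f_j\in P$, and there is a prime $\p$ containing the $f_j$ such that
\[
\dim P/\p=n\quad\text{and}\quad\mult((a_1,\dots,a_n),P/\p)\le D .
\]
\end{lem}

\begin{proof}
We may assume that the rank is a constant $D'$, and write $M_m=P^{D'}/N_m$. Each $P/\m_P^i$ is finite. So, along a subsequence, the given elements and the submodules $N_m$ are eventually constant modulo each $\m_P^i$. Let $N_\infty$ be the limit submodule, and put $M_\infty=P^{D'}/N_\infty$ and $I=(a_1,\dots,a_n)$. Each $f_j^e$ kills $M_\infty$.

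Fix $b\ge1$. For large $m$, the module $M_m/(a_{1,m},\dots,a_{n,m})^bM_m$ has length $l_b=D'\binom{b+n-1}{n}$, and so it is killed by $\m_P^{l_b}$. Hence $M_\infty/(I^b+\m_P^i)M_\infty$ has length $l_b$ for all $i\ge l_b$. By Nakayama's lemma, $M_\infty/I^bM_\infty$ has length $l_b$. Thus $M_\infty$ has dimension $n$ and multiplicity $D'$ with respect to $I$. By the associativity formula for multiplicities, any prime of dimension $n$ in its support will do.
\end{proof}

\section{The non-solvable case}\label{sec:nonsolv}

In this section, we prove Theorem B in case (N). Write $\ad=\End(\rb)$.

\subsection{Choice of Taylor--Wiles primes}
Suppose that $\rb(\sigma)$ has distinct eigenvalues, and let $\mathrm{pr}\in\ad$ be the projection to one of its eigenlines. Then $u\mapsto\tr(\mathrm{pr}\cdot u(\sigma))$ is a well-defined linear form on $H^1(G_S,\ad)$.

\begin{lem}\label{lem:TWN}
There is an integer $n\ge\dim H^1_0(G_S,\ad)-O(1)$ such that, for every $m$, some Taylor--Wiles datum $Q$ of level $m$ and size $n$ has the following property. The linear forms
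\[
u\longmapsto\tr(\mathrm{pr}_q\cdot u(\Fr_q)),\qquad q\in Q,
\]
are independent on $H^1_0(G_S,\ad)$, where $\mathrm{pr}_q$ corresponds to $\alpha_q$.
\end{lem}

\begin{proof}
Since $\SL_2(k_0)$ is perfect, it is also the image of $G_{F_m}$. Its elements with distinct eigenvalues span $\ad$, as one sees from the upper and lower triangular matrices with diagonal $(a,a^{-1})$, $a\ne1$. So their eigenprojections span $\ad$.

Let $L=F(\rb)F_m$. Suppose that $u$ is killed by all the linear forms attached to elements $\sigma\in G_{F_m}$. For $\gamma\in G_L$ we have $u(\gamma\sigma)=u(\gamma)+u(\sigma)$, so $u(\gamma)$ is orthogonal to every eigenprojection. Thus $u$ comes from $H^1(\Gal(L/F),\ad)$. This space has dimension $O(1)$, since $\Gal(L/F)$ has $O(1)$ generators. The lemma now follows from the Chebotarev density theorem.
\end{proof}

\subsection{The bound}

\begin{lem}\label{lem:square}
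For $Q$ as in Lemma \ref{lem:TWN}, we have $a_q\in\m_T^2$ for all $q\in Q$.
\end{lem}

\begin{proof}
Consider a $k$-algebra map $T\to k[\epsilon]$, and write $\epsilon\bar a_q$ for the image of $a_q$. As $\rb$ is absolutely irreducible, the resulting pseudorepresentation comes from a representation $(1+\epsilon c)\rb$, where $c$ is a cocycle \cite[Thm.\ 2.22(i)]{Ch}. By Proposition \ref{prop:hecke}(2), the diagonal part of $c(\tau_q)$ in a Frobenius eigenbasis is $\bar a_q\mathrm{pr}_q$. The off-diagonal part of $\ad$ has no $G_q$-cohomology.

Let $u\in H^1_0(G_S,\ad)$. The local invariants of $\tr(c\cup u)$ sum to zero, and they vanish outside $Q$. So
\[
\sum_{q\in Q}\bar a_q\tr(\mathrm{pr}_q\cdot u(\Fr_q))=0 .
\]
By Lemma \ref{lem:TWN}, every $\bar a_q$ is zero.
\end{proof}

The embedding dimension of $T$ is at most $h^1(G_{S\cup Q},\ad)$, which is bounded independently of $m$. So the rings $T$ are quotients of a single ring $P$, and we may lift the $a_q$ to $\m_P^2$. Lemma \ref{lem:patch} gives
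\[
D\ge\mult((a_1,\dots,a_n),P/\p)\ge\mult(\m_P^2,P/\p)\ge2^n .
\]
By \eqref{eq:standard}, it follows that $h^1(G_S,\ad)=O(\log N)$.

Finally, $\ad$ has a filtration $k\subset\ad^0\subset\ad$ with graded pieces $k$, $W$ and $k$. The long exact sequences give
\[
h^1(G_S,W)\le h^1(G_S,\ad)+1+h^2(G_S,k)=O(\log N).
\]
This proves Theorem B in case (N).

\section{Multiplicities and multidegrees}\label{sec:mult}

This section involves no arithmetic. We use the intersection theory of \cite{Fu}.

\subsection{Weighted degrees}
Let $X$ be an irreducible closed subvariety of a product of two projective spaces over $\kb$, with hyperplane classes $\xi,h$. We put
\[
\wdeg X=\sum_{b}2^{-b}\,(X\cdot\xi^{\dim X-b}h^b).
\]
For a product of three projective spaces, with classes $\xi,h,h'$, we put
\[
\wdeg X=\sum_{b,b'}2^{-b-b'}\,(X\cdot\xi^{\dim X-b-b'}h^bh'^{b'}).
\]
All of these intersection numbers are non-negative.

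Let $P=k[[y_1,\dots,y_\nu,x_1,\dots,x_\mu]]$. Give each $y_i$ weight $1$ and each $x_j$ weight $2$. To form the \emph{initial form} of a non-zero $f\in P$, take its terms of least weight, and among those keep the terms of least degree in $x$. The result is homogeneous in $y$ and in $x$ separately.

\begin{lem}\label{lem:cone}
Let $\p\subset P$ be a prime with $\dim P/\p=n$, and let $Z\subset\kb^\nu\times\kb^\mu$ be the zero set of the initial forms of its elements. Assume that $Z\cap\{x=0\}$ and $Z\cap\{y=0\}$ have dimension less than $n$. Then $Z$ contains the cone over an irreducible variety $X\subset\PP^{\nu-1}\times\PP^{\mu-1}$ of dimension $n-2$ with
\[
\wdeg X\le2\mult(P/\p).
\]
\end{lem}

\begin{proof}
Let $G$ be the quotient of $\kb[y,x]$ by the initial forms, and let $P_{\ge l}$ be the ideal of series of weight at least $l$. The part of $G$ of weight less than $l$ has the same dimension as $P/(\p+P_{\ge l})$. Moreover,
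\[
\m_P^l\subset P_{\ge l}\subset\m_P^{\lfloor l/2\rfloor}.
\]
So $G$ has Krull dimension $n$, and the dimension of this part is at most $(\mult(P/\p)+o(1))\,l^n/n!$.

Let $G'$ be the quotient of $G$ by a minimal prime of dimension $n$. It is bigraded. By the assumption, it defines a variety $X$ of dimension $n-2$. For large $i$ and $j$, the dimension of $G'_{i,j}$ is a polynomial whose top degree part is
\[
\sum_b(X\cdot\xi^{n-2-b}h^b)\frac{i^{n-2-b}j^b}{(n-2-b)!\,b!}.
\]
Its sum over $i+2j<l$ is $(\tfrac12\wdeg X+o(1))\,l^n/n!$, and the lemma follows.
\end{proof}

\subsection{Kernels of generic pairings}\label{subsec:generic}
Fix $\delta\ge1$, and consider the following data over $\kb$.
\begin{itemize}[leftmargin=2em]
\item Vector spaces $H^+,H^-$ of dimensions $r,s$ with $|r-s|\le\delta$, and subspaces $H_0^\pm\subset H^\pm$ of codimension at most $\delta$.
\item A space $\cA$ of pairings $H^+\times H^-\to\kb$. Either $\cA$ consists of all pairings, or $H^+=H^-$ and $\cA$ consists of all alternating pairings.
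\item A finite-dimensional space $V$, a linear surjection $V\to\cA$ written $y\mapsto\Omega_y$, and a subspace $V_0\subset V$ of codimension at most $\delta$.
\end{itemize}

\begin{prop}\label{prop:degree}
There is an absolute constant $c$ such that the following holds when $r\ge c\delta$. Let $X\subset\PP(V)\times\PP(H^+)\times\PP(H^-)$ be closed and irreducible, of dimension at least $\dim V-\delta$. Suppose that
\[
\Omega_y(u,H_0^-)=0\quad\text{and}\quad\Omega_y(H_0^+,u')=0
\]
for every point $(y,u,u')$ of $X$ with $y\in V_0$. Then $\wdeg X\ge(3/2)^r\,r^{-O(\delta)}$.
\end{prop}

\begin{proof}
Put $\nu=\dim V$. For $c$ large we have $\nu\ge r^2/3$. We first replace $X$ by a subvariety of
\[
I=\{(y,u)\in\PP(V)\times\PP(H^+):\Omega_y(u,H^-)=0\}.
\]

Impose the equations of $V_0$ one at a time, choosing an irreducible component each time. The intersections are non-empty, because the dimension stays larger than $r+s$, so that the image in $\PP(V)$ is never a point. No step increases $\wdeg$. We obtain a variety $X_1$ lying over $\PP(V_0)$, with $\dim X_1\ge\nu-2\delta$.

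Let $\min(r,s)-\kappa$ be the generic rank of $\Omega_y$ on $X_1$. The pairings of at most this rank have codimension at least $\kappa(\kappa-1)/2$ in $\cA$. For a general $y$ in the image of $X_1$, each of $u$ and $u'$ is confined to a linear space of dimension at most $\kappa+2\delta$. Hence
\[
\nu-2\delta\le\nu-\kappa(\kappa-1)/2+2(\kappa+2\delta),
\]
and $\kappa=O(\delta)$. Let $X_2$ be the image of $X_1$ in $\PP(V)\times\PP(H^+)$. The general fiber of $X_1\to X_2$ has dimension $b'=O(\delta)$, and $X_1\cdot h'^{b'}$ pushes forward to a positive multiple of $[X_2]$. So $\wdeg X_2\le2^{b'}\wdeg X_1$.

At most $\delta$ further equations, each of the ample class $\xi+h$, cut out $X_2\cap I$. Each multiplies $\wdeg$ by at most $3$. We arrive at an irreducible $X_3\subset I$ with
\[
\dim X_3\ge\nu-O(\delta),\qquad\wdeg X_3\le2^{O(\delta)}\wdeg X .
\]

Next we compute the class of $I$. Fix $u\neq0$. The image of $y\mapsto\Omega_y(u,-)$ is all of $(H^-)^*$ in the first case, and is $u^\perp$ in the alternating case. So $I$ is a projective subbundle of $\PP(V)\times\PP(H^+)$ over $\PP(H^+)$. In the first case, $[I]=(\xi+h)^s$. In the alternating case, $[I]$ is the top Chern class of $u^\perp\otimes\cO(\xi+h)$, and the exact sequence
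\[
0\longrightarrow u^\perp\longrightarrow\cO^{s}\longrightarrow\cO(h)\longrightarrow0
\]
gives $(\xi+2h)[I]=(\xi+h)^s$. The Chow ring of the projective bundle $I$ is generated by $\xi$ and $h$. So in both cases
\[
(\xi+2h)[X_3]=(\xi+h)^s\,\Phi(\xi,h)\quad\text{in }\Z[\xi,h]/(\xi^\nu,h^r),
\]
where $\Phi$ is homogeneous with integer coefficients, of degree $p=O(\delta)$.

Let $\mu_b=X_3\cdot\xi^{\dim X_3-b}h^b$. Since $s+p<\nu$, the relation $\xi^\nu=0$ plays no role, and we may put $\xi=1$:
\[
(1+2h)\sum_b\mu_bh^{r-1-b}\equiv(1+h)^s\,\Phi(1,h)\pmod{h^r}.
\]
The left side is non-zero, so $\Phi(1,h)=\sum_i\phi_ih^i$ is non-zero. For $0\le j\le s+p$, the coefficient of $h^j$ in $(1+h)^s\Phi(1,h)$ is
\[
\sum_i\phi_i\binom{s}{j-i}=\frac{s!}{j!\,(s+p-j)!}\,\Xi(j),\qquad\Xi(j)=\sum_i\phi_i\,(j)_i\,(s+p-j)_{p-i},
\]
where $(a)_i$ is the falling factorial. Thus $\Xi$ is a non-zero polynomial of degree at most $p$ with integer coefficients. Choose an integer $j$ with $2r/3\le j\le2r/3+p+1$ and $\Xi(j)\ne0$. For $c$ large we have $j<\min(r,s)$, and so
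\[
2^{r-j+1}\wdeg X_3\ge\mu_{r-1-j}+2\mu_{r-j}\ge\frac{s!}{j!\,(s+p-j)!}\ge3^r\,2^{-2r/3}\,r^{-O(\delta)},
\]
by Stirling's formula. Since $r-j\le r/3$, this gives the proposition.
\end{proof}

\section{The solvable case}\label{sec:solv}

In this section, we prove Theorem B in cases (R) and (D). Put
\[
H=H^1(G_S,W),\qquad H_0=H_0^1(G_S,W),\qquad H^\pm=H^1(G_{K,S},\chi^{\pm2}).
\]
In case (R) we have $H=H^+\oplus H^-$, and we let $\cA$ be the space of all pairings $H^+\times H^-\to k$. In case (D), Shapiro's lemma identifies both $H^+$ and $H^-$ with $H$, and we let $\cA$ be the space of alternating pairings. Put $H_0^\pm=H_0\cap H^\pm$, $r=\dim H^+$ and $s=\dim H^-$. By \eqref{eq:standard}, $|r-s|$ and the codimensions of $H_0^\pm$ are $O(\delta)$. So it suffices to prove that $r=O(\log N)$. We may assume that $r/\delta$ exceeds any given constant depending on $F$.

\subsection{Cup products}\label{subsec:cup}
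Fix $\sigma_0\in G_{K,S}$ with $\chi(\sigma_0)\ne1$, generating a procyclic group of order prime to $2$. It acts trivially on every Galois $2$-extension of $F$ or $K$. Since $\sigma_0-1$ is invertible on $W$, each class in $H$ contains a unique cocycle vanishing at $\sigma_0$. We always use this cocycle.

Let $\langle\,,\rangle$ be the determinant pairing on $W$, which is $G_S$-invariant. For $u\in H$ and $u'\in H_0$, the class of $u\cup u'$ in $H^2(G_S,k)$ is trivial at all places of $S$. Since $S$ generates the class group, Poitou--Tate duality shows that it is zero. Choose cochains $z_{u,u'}:G_S\to k$, bilinear in $(u,u')$, with
\[
\partial z_{u,u'}=u\cup u'.
\]

Fix $m$, and let $L=K(\chi)F_m$. For $g,g'\in G_L$, define an alternating form on $H$ by
\[
\omega_{g,g'}(u,u')=\langle u(g),u'(g')\rangle+\langle u(g'),u'(g)\rangle .
\]
Let $\gamma$ be the commutator defined by $gg'=\gamma g'g$. All of our cocycles vanish at $\gamma$. Comparing $z_{u,u'}(gg')$ with $z_{u,u'}(g'g)$ gives $z_{u,u'}(\gamma)=\omega_{g,g'}(u,u')$. On the group generated by $\sigma_0$, the cochain $z_{u,u'}$ is a homomorphism, and hence zero. Therefore
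\begin{equation}\label{eq:z}
u(\sigma_0\gamma)=0,\qquad z_{u,u'}(\sigma_0\gamma)=\omega_{g,g'}(u,u').
\end{equation}

\begin{lem}\label{lem:span}
The restrictions of the forms $\omega_{g,g'}$ to $H^+\times H^-$ span $\cA$.
\end{lem}

\begin{proof}
The normal subgroup $\Gal(L/KF_m)$ of $\Gal(L/F)$ has odd order and fixes no non-zero vector of $W$. So $H^1(\Gal(L/F),W)=0$, and no non-zero $u\in H$ vanishes on $G_L$.

The evaluation maps $u\mapsto u(g)$, $g\in G_L$, span a $G_S$-submodule of $\Hom(H,W)$. In case (D), $W$ is absolutely irreducible, so this submodule is everything. In case (R), the characters $\chi^{2}$ and $\chi^{-2}$ are distinct, so it is $\Hom(H^+,\chi^2)\oplus\Hom(H^-,\chi^{-2})$. Now $\omega_{g,g'}$ is bilinear in the two evaluation maps. Hence the span of these forms contains $l\wedge l'$ for all linear forms $l$ on $H^+$ and $l'$ on $H^-$.
\end{proof}

We now choose a Taylor--Wiles datum $Q=Q_0\sqcup Q_1$ of level $m$. First choose elements $\gamma_q\in G_L$ as follows.
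\begin{itemize}[leftmargin=2em]
\item There are $h^1(G_{K,S},\F_2)=O(\delta)$ indices $q\in Q_0$. The corresponding $\gamma_q$ generate the image of $G_L$ in $G_{K,S}^{\mathrm{ab}}/2$.
\item There are $\dim\cA$ indices $q\in Q_1$. The corresponding $\gamma_q$ are commutators, and their forms $\omega_q$ give a basis of $\cA$.
\end{itemize}
Take a finite Galois extension of $F$, unramified outside $S$ and containing $L$, through which all $u$, all $z_{u,u'}$ and all quadratic characters of $G_{K,S}$ factor. By the Chebotarev density theorem, we may choose distinct primes $q$, and decomposition groups $G_q$, such that $\Fr_q=\sigma_0\gamma_q$ in this extension. Put $\alpha_q=\chi(\sigma_0)$ and $\beta_q=\chi(\sigma_0)^{-1}$. Each $q$ splits in $K$, and we write $\q$ for the prime of $K$ determined by $G_q$.

The number $n=\#Q$ does not depend on $m$. Since $H^1(G_q,W)=0$, allowing ramification at $Q$ does not change $H$ or $H^\pm$.

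\begin{lem}\label{lem:recip}
Let $\theta\in\Hom(G_{S\cup Q},\kb)$ be trivial at all places of $S$ and unramified at $Q_0$. Let $u\in H\otimes\kb$, and suppose that $\theta\cup u=0$ in $H^2(G_{S\cup Q},W\otimes\kb)$. Then
\[
\sum_{q\in Q_1}\theta(\tau_q)\,\omega_q(u,u')=0\qquad\text{for all }u'\in H_0 .
\]
\end{lem}

\begin{proof}
Write $\theta\cup u=\partial w$ and $z=z_{u,u'}$. Then $\zeta=w\cup u'+\theta\cup z$ is a $2$-cocycle with values in $\kb=\mu_2\otimes\kb$. Its local invariants sum to zero, and they vanish outside $S\cup Q$.

For $v\in S\cup Q$, we can write $u'|_{G_v}=\partial w_v$ with $w_v\in W$. On $G_v$ we have
\[
\zeta+\partial(w\cup w_v)=\theta\cup z_v,\qquad z_v=z+u\cup w_v,
\]
and $z_v$ is a homomorphism. For $v\in S$, this class vanishes because $\theta$ does. For $q\in Q$, the homomorphism $z_q$ is unramified, so the invariant is $\theta(\tau_q)z_q(\Fr_q)$. This is zero for $q\in Q_0$. For $q\in Q_1$, \eqref{eq:z} allows us to take $w_q=0$, and gives $z_q(\Fr_q)=\omega_q(u,u')$.
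\end{proof}

\subsection{The Cayley--Hamilton algebra}
Let $T$ and $M$ be attached to $Q$ by Proposition \ref{prop:hecke}, and put $G=G_{K,S\cup Q}$. Let $R\subset T$ be the $k$-subalgebra generated by $t(G)$ and $d(G_{S\cup Q})$, and let $\m$ be its maximal ideal. It contains the $a_q$.

Let $\Gamma$ be a finite quotient of $G$ through which $(t,d)|_G$ factors. The residual characters $\chi$ and $\chi^{-1}$ are distinct. So, by \cite[Thm.\ 2.22(ii)]{Ch}, the Cayley--Hamilton quotient of $R[\Gamma]$ is a generalized matrix algebra
\[
\begin{pmatrix}R&B\\ C&R\end{pmatrix}
\]
in the sense of \cite[\S1.3]{BC}. We take its idempotents to be the eigenprojections of a lift of $\sigma_0$ to $G$. Writing $g_{ij}$ for the entries of $g\in G$, we have
\[
t(g)=g_{11}+g_{22},\qquad d(g)=g_{11}g_{22}-g_{12}g_{21}.
\]
The $g_{12}$ generate $B$, the $g_{21}$ generate $C$, and $(bc)b'=(b'c)b$ for $b,b'\in B$ and $c\in C$.

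Let $J=BC\subset\m$ be the reducibility ideal. Modulo $J$, the diagonal entries are characters $\psi_1,\psi_2$ lifting $\chi,\chi^{-1}$. They are determined by $(t,d)$ through formulas like \eqref{eq:chars}. It follows that $\psi_2$ is unramified at each $\q$, and that in case (D) it is the conjugate of $\psi_1$.

Let $V_1=\Hom_k(\m/(\m^2+J),k)$. An element $y\in V_1$ is a $k$-algebra map $R/J\to k[\epsilon]$. We write
\[
\psi_1\mapsto\chi(1+\epsilon\eta_1),\qquad\psi_2\mapsto\chi^{-1}(1+\epsilon\eta_2),\qquad d\mapsto1+\epsilon\theta_y .
\]
The homomorphisms $\eta_1,\eta_2:G\to k$ and $\theta_y:G_{S\cup Q}\to k$ determine $y$, and $\theta_y|_G=\eta_1+\eta_2$. Because the characteristic is $2$,
\begin{equation}\label{eq:ratio}
\psi_1\psi_2^{-1}\mapsto\chi^2(1+\epsilon\theta_y).
\end{equation}

\begin{lem}\label{lem:tangent}
\ 
\begin{enumerate}[leftmargin=2em]
\item The kernel of the map $V_1\to k^Q$, $y\mapsto(\theta_y(\tau_q))_q$, has dimension $O(\delta)$.
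\item Let $V_1'\subset V_1$ be the subspace on which $\eta_1$ and $\eta_2$ are unramified at all odd places above $S$. Then $\dim V_1'\le n-\#\Sigma+c_1$, where $c_1$ depends only on $F$ and not on $\#\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
We know that $\eta_2$ is unramified at $\q$, so $\theta_y(\tau_q)=\eta_1(\tau_q)$. In case (D), $\eta_1$ is unramified at the conjugate of $\q$. So on the kernel in (1), all three homomorphisms are unramified above $Q$. This proves (1).

Let $Y$ be the group of homomorphisms $\eta:G_K\to\F_2$ that are unramified outside $2$, $\infty$ and the primes $\q$, and that satisfy
\[
\sum_{\mathfrak{l}\mid\ell}\eta(\Fr_{\mathfrak{l}})=0\qquad\text{for all }\ell\in\Sigma.
\]
By Proposition \ref{prop:hecke}(3), $\eta_1+\eta_2$ vanishes on the Frobenius elements above $\Sigma$. In case (D), it follows that $y\mapsto\eta_1$ maps $V_1'$ to $Y\otimes k$, with kernel of dimension at most $1$. In case (R), $\eta_2$ is unramified outside $2\infty$ for $y\in V_1'$. So the subspace where $\eta_2=0$ has codimension $O(1)$, and $y\mapsto\eta_1$ embeds it in $Y\otimes k$.

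We apply the Greenberg--Wiles formula to $Y$, viewed as a Selmer group for $\Ind_K^F\F_2$. Each $q\in Q$ contributes $1$, each $\ell\in\Sigma$ contributes $-1$, and the places above $2\infty$ contribute $O(1)$. Thus
\[
\dim Y\le n-\#\Sigma+\dim Y^\perp+O(1).
\]
The dual Selmer group $Y^\perp$ consists of quadratic characters of $G_{K,S}$ that vanish on every $\Fr_\q$. By the choice of $Q_0$, these vanish on $G_L$. As $\Gal(L/K)$ has $O(1)$ generators, $\dim Y^\perp=O(1)$. None of these constants involves $\#\Sigma$.
\end{proof}

Since $\#\Sigma=c_1+1$, we have $\dim V_1'<n$.

\subsection{Relations in the reducibility ideal}
Choose a basis $u_1,\dots,u_r$ of $H^+$, represented by cocycles on $G_{K,S}$ that vanish at $\sigma_0$. The function
\[
\beta:G\longrightarrow B/JB,\qquad\beta(g)=g_{12}\psi_2(g)^{-1},
\]
is a cocycle for the character $\psi_1\psi_2^{-1}$, and it vanishes at our lift of $\sigma_0$. So there are $b_1,\dots,b_r\in B$ with $\beta\equiv\sum_iu_ib_i$ modulo $\m B$. They generate $B$. In the same way, a basis of $H^-$ gives generators $c_1,\dots,c_s$ of $C$.

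Let $y_1,\dots,y_\nu\in\m$ lift a basis of $\m/(\m^2+J)$. We get a surjection
\[
P=k[[y_1,\dots,y_\nu,\ x_{ij}]]\longrightarrow R,\qquad x_{ij}\mapsto b_ic_j .
\]
We regard the $y_l$ as coordinates on $V_1$, and the $x_{ij}$ as coordinates on $H^+\otimes H^-$. Initial forms are as in \S\ref{sec:mult}.

\begin{prop}\label{prop:relations}
There are elements $f\in P$, with $f^e$ mapping to zero in $R$, such that every common zero $(y,x)$ over $\kb$ of their initial forms has these properties:
\begin{enumerate}[leftmargin=2em]
\item $x=u\otimes u'$ is a pure tensor.
\item If $x\neq0$, then $\theta_y\cup u=\theta_y\cup u'=0$ in $H^2(G_{S\cup Q},W\otimes\kb)$.
\item $y\in V_1'\otimes\kb$.
\end{enumerate}
\end{prop}

\begin{proof}
The identity $(bc)b'=(b'c)b$ shows that the $2\times2$ minors of $(x_{ij})$ vanish in $R$. This gives (1).

For (2), write $\theta_y=\sum_l\theta_ly_l$, and work in $B_2=B/(\m^2+J)B$. There we have $\beta=\sum_iu_ib_i+\beta'$, where $\beta'$ takes values in $\m B_2$. The group $G$ acts on $\m B_2$ through $\chi^2$. By \eqref{eq:ratio}, the cocycle condition for $\beta$ reads
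\[
\partial\beta'=\sum_{l,i}(\theta_l\cup u_i)\,y_lb_i .
\]
So the right side is zero in $H^2(G,\chi^2)\otimes\m B_2$. Apply a linear form $\varphi$ on $H^2(G,\chi^2)$, and multiply by $c_j$. We find that
\[
\sum_{l,i}\varphi(\theta_l\cup u_i)\,y_lb_ic_j\in(\m^2+J)J .
\]
The ideal on the right is the image of an ideal of $P$ whose elements have weight at least $4$. Hence the weight $3$ form $\sum_{l,i}\varphi(\theta_l\cup u_i)y_lx_{ij}$, if non-zero, is the initial form of a relation. At a point with $x=u\otimes u'\ne0$, the vanishing of all these forms means that $\theta_y\cup u=0$ in $H^2(G,\chi^2)\otimes\kb$. Since $\theta_y$ is defined on $G_{S\cup Q}$, cup product with it commutes with the Shapiro isomorphism. This gives the first equation in (2). The second follows from the same argument with $C$.

For (3), let $g\in G$ lie in an inertia group at an odd place above $S$. Let $\mathfrak{a}\subset R$ be the ideal generated by $t(g)-\tr\rb(g)$ and $d(g)-1$. Since $e$ is a power of $2$, Proposition \ref{prop:hecke}(4) shows that every element of $\mathfrak{a}$ has $e$th power zero. We have $g_{11}^2-t(g)g_{11}+d(g)\in J$, and so
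\[
(g_{11}-\chi(g))(g_{11}-\chi(g)^{-1})\in J+\mathfrak{a}.
\]
The second factor is either a unit or equal to the first. In both cases $(g_{11}-\chi(g))^2\in J+\mathfrak{a}$.

Lift $g_{11}-\chi(g)$ to $f_0\in P$. The weight $1$ part of $f_0$ is the linear form $y\mapsto\chi(g)\eta_1(g)$. There is an $f_1$ in the ideal $(x_{ij})$ such that $f=f_0^2+f_1$ maps into $\mathfrak{a}$. If the linear form is non-zero, then its square is the initial form of $f$. The same argument applies to $g_{22}$ and $\eta_2$, and (3) follows.
\end{proof}

\subsection{The bound}
We now let $m$ vary. By Lemma \ref{lem:tangent}(1), $\nu\le n+O(\delta)$. So we may assume that $\nu$, and hence $P$, is constant. The initial forms constructed in Proposition \ref{prop:relations} have weight at most $3$ and coefficients in the finite field $k$. So we may also assume that the set of these forms is constant. For each $m$, keep one element $f$ for each form, and lift the $a_q$ to $P$.

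A limit of elements with a given initial form has that initial form. Lemma \ref{lem:patch} therefore gives a prime $\p\subset P$ with
\[
\dim P/\p=n,\qquad\mult(P/\p)\le D,
\]
whose initial forms include all of ours. Fix one $m$ in our sequence. Then every point of the zero set $Z$ of Lemma \ref{lem:cone} satisfies (1)--(3) of Proposition \ref{prop:relations}.

By (3), $\dim(Z\cap\{x=0\})\le\dim V_1'<n$. By (1), $\dim(Z\cap\{y=0\})\le r+s-1$, which is less than $n$ because $n\ge\dim\cA$ and $r/\delta$ is large. So Lemma \ref{lem:cone} applies. By (1), it gives an irreducible variety
\[
X\subset\PP(V_1)\times\PP(H^+)\times\PP(H^-)
\]
over $\kb$, of dimension $n-2$. The hyperplane class of $\PP(H^+\otimes H^-)$ restricts to $h+h'$. So the weighted degree of $X$ in the triple product is at most the one in Lemma \ref{lem:cone}, and $\wdeg X\le2D$.

It remains to supply the data of \S\ref{subsec:generic}. By Lemma \ref{lem:tangent}(1), we can embed $V_1\otimes\kb$ in $V=\kb^Q\oplus\kb^{O(\delta)}$ so that the $q$th coordinate is $y_q=\theta_y(\tau_q)$. Then $\dim X\ge\dim V-O(\delta)$. The map
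\[
V\longrightarrow\cA\otimes\kb,\qquad y\longmapsto\Omega_y=\sum_{q\in Q_1}y_q\,\omega_q,
\]
is surjective by the choice of $Q_1$. Requiring $\theta_y$ to be trivial at $S$ and unramified at $Q_0$ imposes $O(\delta)$ linear equations on $V_1$. Extend them to $V$, and let $V_0$ be the space of solutions. For $(y,u,u')\in X$ with $y\in V_0$, Proposition \ref{prop:relations}(2) and Lemma \ref{lem:recip} give
\[
\Omega_y(u,H_0^-)=0\quad\text{and}\quad\Omega_y(H_0^+,u')=0 .
\]
So Proposition \ref{prop:degree} applies, with a constant multiple of $\delta$ in place of $\delta$. It gives
\[
(3/2)^r\le2D\,r^{O(\delta)},\qquad\text{that is,}\qquad r=O(\log N+\delta\log r).
\]
If $r\le(\log N)^2$, then \eqref{eq:delta} shows that $r=O(\log N)$. Otherwise $r=O(\sqrt r\log r)$, and $r=O(1)$. This completes the proof of Theorem B.

\section{Applications to ranks}\label{sec:app}

\subsection{Selmer groups}

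\begin{proof}[Proof of Corollary C]
Take $\n=2\fc$. Let $\Lambda$ be a stable lattice in $V_{\pi,\lambda}(j)$, and let $\varpi$ be a uniformizer of its coefficient ring. The group $H^1(G_S,\Lambda)/\varpi$ embeds in $H^1(G_S,\Lambda/\varpi)$, and $\Lambda/\varpi$ has semisimplification $\rb$. By Theorem B,
\[
\dim H^1(G_S,V_{\pi,\lambda}(j))\le h^1(G_S,\rb)=O(\log2\Nm\fc).
\]
The Bloch--Kato Selmer group is a subspace of this cohomology group, which gives (1). In the situation of (2), the Kummer map embeds $(A(F)\otimes\Q)\otimes_EE_\lambda$ in $H^1(G_S,V_{\pi,\lambda})$. The dimension of this space over $E_\lambda$ is $\rank A(F)/\dim A$.
\end{proof}

\subsection{Abelian varieties over $\Q$}

\begin{proof}[Proof of Theorem A]
By \cite[Thm.\ 2.1]{Ri2}, $A$ is isogenous to a power of a simple abelian variety whose endomorphism algebra is a number field $E$ of degree equal to its dimension. This field is the center of $\End_\Q(A)\otimes\Q$. It lies in the given totally real field, so it is totally real. Both sides of the inequality are additive and invariant under isogeny, so we may assume that $A$ is simple.

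By \cite[Thm.\ 4.4]{Ri2} and Serre's conjecture \cite{KW}, $A$ is isogenous to $A_f$ for a weight two newform $f$ with coefficient field $E$. Its character is trivial. Indeed, a newform with real coefficients and non-trivial character has complex multiplication by that character, which is then odd; this is impossible in weight two.

Let $N\ge11$ be the level of $f$. Then $N_A=N^{\dim A}$ by \cite{Ca}, and Corollary C(2) gives
\[
\rank A(\Q)=O(\dim A\cdot\log N)=O(\log N_A). \qedhere
\]
\end{proof}

\end{document}
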